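\documentclass[11pt]{article}

\usepackage{amsfonts,amsmath,amsthm,amssymb}
\usepackage{mathtools}
\usepackage{enumitem}
\usepackage[margin=1.1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage[colorlinks, citecolor=blue, urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\step}[1]{\medskip\emph{#1}\quad}

\begin{document}

\title{Convergence of the particle method for inverting\\ the Markovian projection}
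\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Local stochastic volatility (LSV) models are calibrated in practice by the particle method of Guyon and Henry-Labord\`ere, which formally solves a singular McKean--Vlasov equation. We prove that the method converges as the number of particles grows and the time step and bandwidth tend to zero. The limit is the unique solution of the unregularized equation. The leverage function and the prices of smooth path-dependent payoffs converge at a polynomial rate, and the customary bandwidth $N^{-1/5}$ is covered. The time horizon is arbitrary. The stochastic variance may be non-Markovian, rough and correlated with the price. It must be bounded above and below, but its range need not be small. The initial log-price is assumed to have a density with exponential tails.
\end{abstract}

\section{Introduction}\label{sec:1}
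The Markovian projection of Gy\"ongy \cite{Gyongy}, extended by Brunick and Shreve \cite{BS}, replaces an It\^o process by a solution of a Markovian SDE with the same one-dimensional marginal laws. Model calibration calls for the reverse operation. Option prices determine a local volatility model
\begin{equation}\label{eq:LV}
	d\widehat X_t = -\tfrac12\sigma^2(t,\widehat X_t)\,dt + \sigma(t,\widehat X_t)\,d\widehat B_t
\end{equation}
for the log-price (Dupire \cite{Dupire}), and one looks for a model with a prescribed stochastic variance $\eta$ which projects onto \eqref{eq:LV}. The calibrated local stochastic volatility (LSV) model is
\begin{equation}\label{eq:LSV}
	dX_t = -\tfrac12\eta_t\ell(t,X_t)\,dt + \sqrt{\eta_t\ell(t,X_t)}\,dB_t,\qquad
	\ell(t,x) = \frac{\sigma^2(t,x)}{\E[\eta_t \,|\, X_t = x]}.
\end{equation}
We call $\ell$ the leverage function; it is the square of the quantity that usually has this name.

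The standard way to compute $\ell$ is the particle method of Guyon and Henry-Labord\`ere \cite{GHL12,GHL14}. One simulates $N$ copies of \eqref{eq:LSV} with an Euler step $h$, and at each step replaces the conditional expectation by a kernel regression over the copies with bandwidth $\eps$, typically of order $N^{-1/5}$. The output is used to price path-dependent options. These prices are not determined by \eqref{eq:LV}, so a good fit to European options does not validate them. The basic question is whether they converge as $N\to\infty$ and $h,\eps\to0$, to a limit that is independent of the numerical parameters.

One obstacle is that \eqref{eq:LSV} has been solved only in special cases; see \cite{BBHS} for a recent account. Abergel and Tachet \cite{AT} treat short times and small perturbations. Jourdain and Zhou \cite{JZ} obtain existence for a finite-state factor under a condition on its range, and Lacker, Shkolnikov and Zhang \cite{LSZ} study stationary solutions. The analogous problem for jump processes is better understood. Alfonsi, Labart and Lelong \cite{ALL} analyze it by means of a particle system. Larsson and Long \cite{LL} solve it for an exogenously given factor which is bounded above and below, with no Markov structure and no restriction on the bounds. We adopt their type of hypothesis and return to the diffusion problem which motivated them.

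The convergence results available for the particle method concern either a modified equation or the one-dimensional marginals. Bayer, Belomestny, Butkovsky and Schoenmakers \cite{BBBS} and Reisinger and Tsianni \cite{RT} prove propagation of chaos with the regularization held fixed. Djete \cite{Djete} obtains particle approximations for a model whose volatility also depends on the density of the price. Mustapha \cite{Mustapha} lets the bandwidth tend to zero, more slowly than $(\log N)^{-1/4}$, in a regularized equation. His factor is independent of $B$, constant in time and finitely valued, and both its range and the initial density must be small. Friz, Jourdain, Wagenhofer and Zhou \cite{FJWZ} allow a general bounded correlated factor. They estimate the error in European prices, with a sampling term bounded by $N^{-1/2}$ times a factor that grows at least exponentially in $1/h$.

In this paper we prove that the fully discrete method converges to \eqref{eq:LSV} itself (Theorem~\ref{thm:main}). The factor $\eta$ is any process that is bounded above and below and is $H$-H\"older continuous, with a H\"older constant that has all moments. The correlation is any number in $(-1,1)$. For every $\alpha<2H$, the errors in the leverage function and in smooth multi-date payoffs are $O((\eps+\sqrt h)^\alpha)$, provided $N$ exceeds an explicit polynomial in $1/h$ and $1/\eps$. No relation between $h$ and $\eps$ is required. To identify the limit, we also prove existence and uniqueness for \eqref{eq:LSV}. There are two further restrictions: $X_0$ has a density with exponential tails, which may be arbitrarily concentrated, and the regression is extrapolated periodically outside a growing window.

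The main point is to show that the computed leverage function cannot oscillate at any scale. At the scale of $\eps$ and $\sqrt h$, this comes from the fact that the linearized scheme is a strict contraction, whatever the kernel and the range of $\eta$ (Lemma~\ref{lem:resolvent}). At larger scales we use the familiar strategy of blow-up followed by a Liouville theorem (Theorem~\ref{thm:liouville}). The Liouville theorem rests on a linear equation for the Stieltjes transform of the conditional law of $\eta$. The same algebra produces the Riemann invariants of the hyperbolic systems of chromatography \cite{RAA,Temple}. We combine it with a version of Harris's theorem in the spirit of \cite{HM,BCGM}, and with analytic dependence of a dominant direction on a parameter, as in Ruelle \cite{Ruelle}.

The paper is organized as follows. Section~\ref{sec:2} defines the algorithm and studies the problem with a frozen factor. Section~\ref{sec:3} proves a uniform H\"older estimate for the scheme. Section~\ref{sec:4} proves convergence. We use the following conventions:
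\begin{itemize}[nosep]
	\item $\N=\{0,1,2,\dots\}$, and the horizon $T>0$ is fixed.
	\item $[f]_\alpha$ is the $\alpha$-H\"older seminorm on $\R$, and $\la f,\phi\ra$ is the integral of $\phi$ against a function or distribution $f$. Primes denote derivatives in space.
	\item $\|\cdot\|_q$ is the norm of $L^q(\Omega)$, and $\|\cdot\|$ is the norm of $L^2(\R)$.
	\item $\widehat f$ is the Fourier transform, $K_\eps\coloneqq\eps^{-1}K(\cdot/\eps)$, and $G_a$ is the centered Gaussian kernel with variance $a\ge0$.
	\item $c$ and $C$ are positive constants that may change from line to line. They never depend on $h$, $\eps$ or $N$.
\end{itemize}

\section{Preliminary Results}\label{sec:2}
We first set up the model and the algorithm. We then prove two results on the problem seen at small scales, where $\eta$ does not move.

\subsection{Basic Concepts}

\begin{assumption}\label{asm}
	Let $0<L<U$, $H\in(0,1/2]$, $\rho\in(-1,1)$ and $0<\mu\le\Lambda$. Assume that:
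	\begin{enumerate}[label=(\roman*), nosep]
		\item $\eta$ takes values in $[L,U]$, and $|\eta_t-\eta_s|\le\Xi|t-s|^H$ for a random variable $\Xi$ with finite moments of all orders. The process $W$ is a Brownian motion in the usual augmentation $\mathbb F=(\F_t)$ of the filtration generated by $(\eta,W)$.
		\item $\sigma:[0,T]\times\R\to[L,U]$ satisfies $|\sigma(t,x)-\sigma(s,y)|\le C(|t-s|^{1/2}+|x-y|)$.
		\item $u_0$ is a probability density, $\log u_0$ is $\Lambda$-Lipschitz, and $u_0(x)\le Ce^{-\mu|x|}$.
		\item $K$ is a Lipschitz probability density with $K(x)+|K'(x)|\le Ce^{-cx^2}$ a.e.
	\end{enumerate}
\end{assumption}

This assumption is in force throughout. Condition (i) holds for the variance of the Heston, multi-factor Bergomi and rough Bergomi models once it is floored and capped at arbitrary levels. Condition (iii) holds with $\mu=\Lambda$ for every Laplace density. Condition (iv) covers the Gaussian and quartic kernels.

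Let $X_0$ have density $u_0$ and let $Z$ be a Brownian motion, with $X_0$, $Z$ and $\F_T$ independent. Set $B\coloneqq\rho W+\sqrt{1-\rho^2}Z$. As in \cite{LL}, the exogeneity of $\eta$ is expressed through immersion. We write $\mathbb F\hookrightarrow\mathbb G$ if $\mathbb F\subseteq\mathbb G$ and every $\mathbb F$-martingale is a $\mathbb G$-martingale.

\begin{definition}\label{def:solution}
	A \emph{solution} of \eqref{eq:LSV} consists of a measurable $\ell:[0,T]\times\R\to[L^2/U,U^2/L]$ and a process $X$, on a space carrying a copy of $(X_0,\eta,W,Z)$ and a filtration $\mathbb G=(\mathcal G_t)$, such that:
	\begin{enumerate}[label=(\roman*), nosep]
		\item $X$ and $Z$ are $\mathbb G$-adapted, $\mathbb F\hookrightarrow\mathbb G$, and $Z$ is a Brownian motion in $(\mathcal G_t\vee\F_T)$;
		\item $X$ starts from $X_0$ and satisfies the SDE in \eqref{eq:LSV};
		\item $\ell(t,X_t)\,\E[\eta_t\,|\,X_t]=\sigma^2(t,X_t)$ a.s., for a.e.\ $t$.
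	\end{enumerate}
\end{definition}

No regularity of $\ell$ is required. By \cite{BS} and uniqueness for \eqref{eq:LV}, every solution has the one-dimensional marginals of \eqref{eq:LV} started from $u_0$.

We now describe the algorithm. Fix $\alpha\in(0,2H)$. Given a step $h=T/\bar n$ and a bandwidth $\eps>0$, let
\[
	t_k\coloneqq kh,\qquad \eta_k\coloneqq\eta_{t_k},\qquad \delta\coloneqq\eps+\sqrt h .
\]
The points of $\delta^{1+\alpha}\mathbb Z$ are called \emph{nodes}, and $R$ is the smallest node with $e^{-\mu R}\le\delta^\alpha$. We take $\delta<1$ so small that $R\ge2$. Let $\sigma_R(t,\cdot)$ be the continuous $2R$-periodic function which equals $\sigma(t,\cdot)$ on $[-R+1,R-1]$ and is affine on $[R-1,R+1]$. Put
\[
	K^R_\eps(x)\coloneqq\sum_{j\in\mathbb Z}K_\eps(x+2jR),\qquad
	\varpi(x)\coloneqq\sum_{j\in\mathbb Z}u_0(x+2jR).
\]
Then $\log\varpi$ is $\Lambda$-Lipschitz, and
\begin{equation}\label{eq:varpi}
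	c\,\delta^{\alpha\Lambda/\mu}\le\varpi\le C \ \text{ on }\R,\qquad 0\le\varpi-u_0\le C\delta^\alpha\ \text{ on }[-R,R].
\end{equation}

\begin{definition}
	A \emph{table} is a family $m=(m_k)_{0\le k\le\bar n}$ of continuous $2R$-periodic functions which are affine between nodes and whose values at nodes lie in $[L,U]\cap(L+\delta^2\N)$. Its leverage function is $\ell_k\coloneqq\sigma_R^2(t_k,\cdot)/m_k$, and we write $\ell^m(t,\cdot)\coloneqq\ell_k$ for $t\in[t_k,t_{k+1})$. Its \emph{Euler process} $X^m$ starts from $X_0$ and satisfies
	\begin{equation}\label{eq:euler}
		X^m_t=X^m_{t_k}-\tfrac12\eta_k\ell_k(X^m_{t_k})(t-t_k)+\sqrt{\eta_k\ell_k(X^m_{t_k})}\,(B_t-B_{t_k}),\quad t\in[t_k,t_{k+1}].
	\end{equation}
\end{definition}

\begin{definition}[Particle Method]\label{def:particle}
	Let $(X^i_0,\eta^i,B^i)_{i\le N}$ be independent copies of $(X_0,\eta,B)$. For $k=0,1,\dots$, let $m^N_k(x)$ at a node $x$ be the ratio
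	\[
		\frac{\sum_{i=1}^N\eta^i_k\,K^R_\eps(x-X^i_{t_k})}{\sum_{i=1}^NK^R_\eps(x-X^i_{t_k})}
	\]
	rounded down to $L+\delta^2\N$, with $0/0\coloneqq L$. Interpolate linearly, and advance each $X^i$ by \eqref{eq:euler} using its own $(\eta^i,B^i)$. This defines a random table $m^N$, whose leverage function we denote by $\ell^N$.
\end{definition}

This is the method of \cite{GHL12,GHL14}, with a constant bandwidth, linear interpolation, periodic extrapolation and finite precision. Nothing is added to the denominator.

\subsection{The Frozen Problem}
Suppose that $\eta$ is constant in time, that $\sigma$ is constant, that there is no drift, and that the marginal density of $X$ is flat. Then the conditional law $\nu_{t,x}$ of $\eta$ given $X_t=x$ satisfies the nonlinear system \eqref{eq:frozen} below. We write $\nu(f)$ for $\int f(v)\,\nu(dv)$.

\begin{theorem}[Liouville Theorem]\label{thm:liouville}
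	Let $(\nu_{t,x})_{t\le0,\,x\in\R}$ be a weakly continuous family of probability measures on $[L,U]$, and let $\ell$ be a H\"older continuous function such that $\ell(t,x)\nu_{t,x}(v)$ is a positive constant. Suppose that for every smooth $f$,
	\begin{equation}\label{eq:frozen}
		\partial_t\nu(f)=\tfrac12\partial_x^2\bigl(\ell\,\nu(vf)\bigr)
	\end{equation}
	in the sense of distributions on $(-\infty,0)\times\R$. Then $\ell(0,\cdot)$ is constant.
\end{theorem}

We will use the Harnack inequality of Krylov and Safonov \cite{KS} in the following form. If $g\ge0$ solves $\partial_tg+ag''=0$ on $(-\infty,\tau_3)\times\R$ with $a$ between two positive constants, and $\tau_1<\tau_2<\tau_3$, then $\sup_{|x|\le A}g(\tau_2,x)\le C\inf_{|x|\le A}g(\tau_1,x)$. Here $C$ depends only on those two constants, on $A$ and on the $\tau_i$.

\begin{proof}
	We divide the proof into four steps.

	\step{Step 1: A family of linear equations.} For $z\in\mathbb C\setminus[L,U]$ let
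	\[
		F_z(t,x)\coloneqq\int\frac{v}{v-z}\,\nu_{t,x}(dv).
	\]
	The function $f(v)=v/(v-z)$ satisfies $vf=v+zf$. Since $\ell\,\nu(v)$ is constant, \eqref{eq:frozen} gives
	\begin{equation}\label{eq:lax}
		\partial_tF_z=\tfrac z2\,\partial_x^2(\ell F_z).
	\end{equation}
	This equation has no singularity at $z\in[L,U]$. We will show that $F_z$, suitably normalized, has none either.

	Let $s_k\coloneqq1-4^k$, $k\in\N$, and at time $s_k$ use the coordinate $y=2^{-k}x$. Let $\mathcal B$ be the space of distributions $f$ with a primitive in $L^2(e^{-3|y|}dy)$, normed by the smallest norm of a primitive. For primitives, \eqref{eq:lax} reads $\partial_tg=\frac z2(\ell g')'$. This equation is coercive, uniformly for $\operatorname{Re}z>L/4$ and $|z|<4U$. Solving it from $s_{k+1}$ to $s_k$ therefore defines operators $M_k(z)$ on $\mathcal B$ which are holomorphic in $z$ and bounded uniformly in $k$ and $z$. They map $F_z(s_{k+1},x)\,dx$ to $F_z(s_k,x)\,dx$.

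	In Steps 1--3 we fix a real $z\in[L/2,2U]$, and all constants are uniform in $z$ and $k$. Then $M_k=M_k(z)$ is the transition kernel of the diffusion with generator $\frac z2\ell\partial_x^2$, as one sees by mollifying $\ell$. For a signed measure $f$ let $|f|_*\coloneqq\int e^{-|y|}\,d|f|$. Increments of the diffusion are sub-Gaussian and the coordinate doubles at each step, so
	\begin{equation}\label{eq:lyap}
		\int e^{-|y'|}M_k(y,dy')\le Ce^{-2|y|}.
	\end{equation}
	Moreover,
	\begin{equation}\label{eq:smooth}
		\|f\|_{\mathcal B}\le C|f|_*,\qquad |M_kf|_*\le C\|f\|_{\mathcal B}.
	\end{equation}
	The first bound is clear. For the second, the energy estimate bounds $g'$ in $L^2(e^{-3|y|}dy)$, hence in $L^1(e^{-2|y|}dy)$, at some intermediate time. From that time on we argue as for \eqref{eq:lyap}.

	Let $\pi_k$ be the law at time $s_k$ of the diffusion started from $0$ at the midpoint of $[s_{k+1},s_k]$. The Harnack inequality gives, for every $A>0$,
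	\begin{equation}\label{eq:doeblin}
		M_k(y,\cdot)\ge c_A\pi_k,\qquad |y|\le A.
	\end{equation}
	Fix $\chi\in C_c^\infty(\R;[0,1])$ with $\la\pi_k,\chi\ra\ge1/2$ for all $k$ and $z$. Then $\la M_kf,\chi\ra\ge\frac12c_Af([-A,A])$ for $f\ge0$. In particular, $\la M_kf,\chi\ra\ge c\la f,\chi\ra$.

	\step{Step 2: Loss of memory.} Define $g_0(y)\coloneqq e^{-|y|}$ and $g_{k+1}(y)\coloneqq\int g_k(y')M_k(y,dy')$. These are time slices of a positive solution of the backward equation. By the Harnack inequality, or by \eqref{eq:doeblin} if $k=0$,
	\begin{equation}\label{eq:harnack}
		\inf_{|y|\le A}g_{k+1}\ge c_A\sup_{|y|\le A}g_k,\qquad \la\pi_k,g_k\ra\ge c\,g_k(0).
	\end{equation}
	Let $\theta_k\coloneqq\sup_ye^{|y|}g_k(y)/g_k(0)$. By \eqref{eq:lyap} and \eqref{eq:harnack}, $e^{|y|}g_{k+1}(y)/g_{k+1}(0)\le C\theta_ke^{-|y|}$. This is at most $\theta_k/2$ for $|y|>A$, if $A$ is large. For $|y|\le A$ and any $A'$ we have
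	\[
		g_{k+1}(y)\le\sup g_k\le g_{k+1}(0)\max\{1/c_{A'},\,C\theta_ke^{-A'}\}.
	\]
	Taking $A'$ large gives $\theta_{k+1}\le\max\{\theta_k/2,C\}$. Hence $(\theta_k)$ is bounded, and
	\begin{equation}\label{eq:g}
		c_A\,g_k(0)\mathbf 1_{\{|y|\le A\}}\le g_{k+1}(y)\le Cg_k(0)e^{-2|y|}.
	\end{equation}

	We claim that there is $\vartheta<1$ such that
	\begin{equation}\label{eq:memory}
		|M_0\cdots M_{n-1}f|_*\le C\vartheta^ng_n(0)|f|_*\qquad\text{whenever }\la f,g_n\ra=0.
	\end{equation}
	Let $f_n\coloneqq f$ and $f_k\coloneqq M_kf_{k+1}$, so that $\la f_k,g_k\ra=0$. Put $a_k\coloneqq\la|f_k|,g_k\ra$ and $b_k\coloneqq g_k(0)|f_k|_*$. Then $a_k\le a_{k+1}$, and \eqref{eq:lyap} and \eqref{eq:g} give $b_k\le\frac12b_{k+1}+C_1a_{k+1}$. If $b_{k+1}>4C_1a_{k+1}$, it follows that $b_k\le\frac34b_{k+1}$. Otherwise, \eqref{eq:g} shows that for a fixed large $A$ the set $\{|y|>A\}$ contributes at most $a_{k+1}/4$ to $a_{k+1}$. Since $\la f^\pm_{k+1},g_{k+1}\ra=a_{k+1}/2$, both $f^+_{k+1}$ and $f^-_{k+1}$ then give mass at least $ca_{k+1}/g_k(0)$ to $[-A,A]$. By \eqref{eq:doeblin} and \eqref{eq:harnack}, $a_k\le(1-c_1)a_{k+1}$ for some $c_1\in(0,1)$. In both cases the quantity $a+\frac{c_1}{2C_1}b$ decreases by a fixed factor from $k+1$ to $k$. As $a_n\le Cb_n$, this proves \eqref{eq:memory}. The same argument applies with the index $0$ replaced by any other.

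	\step{Step 3: Nonnegative fixed points are attracting.} On $\mathcal X\coloneqq\ell^\infty(\N;\mathcal B)$ consider the map
	\[
		\Phi_z(w)_k\coloneqq\frac{M_k(z)w_{k+1}}{\la M_k(z)w_{k+1},\chi\ra}.
	\]
	Let $w\in\mathcal X$ be a fixed point consisting of nonnegative measures. Then $\la w_k,\chi\ra=1$, so the denominators are at least $c$, and $\sup_k|w_k|_*<\infty$ by \eqref{eq:smooth}. For $A$ large, \eqref{eq:lyap} gives
	\[
		|w_k|_*\le\frac{Ce^{-A}|w_{k+1}|_*+Cw_{k+1}([-A,A])}{\la M_kw_{k+1},\chi\ra}\le\tfrac12|w_{k+1}|_*+C.
	\]
	Thus $c\le|w_k|_*\le C$, with constants that do not depend on $w$.

	Write $M\coloneqq M_0\cdots M_{n-1}$. The derivative of the iterate $\Phi_z^n$ at $w$ is given by
	\[
		(D\Phi_z^n(w)f)_0=\frac{Mf_n-\la Mf_n,\chi\ra w_0}{\la Mw_n,\chi\ra}.
	\]
	The denominator equals $\la w_n,g_n\ra/|w_0|_*$, which is comparable to $g_n(0)$. The numerator is unchanged if we subtract a multiple of $w_n$ from $f_n$, and a multiple of size at most $C|f_n|_*$ makes $f_n$ orthogonal to $g_n$. By \eqref{eq:memory}, the quotient has norm at most $C\vartheta^n|f_n|_*$. The other coordinates are treated in the same way. Spending one iteration to apply \eqref{eq:smooth}, we find a fixed $n$ for which $D\Phi^n_z(w)$ has norm at most $1/4$ on $\mathcal X$.

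	\step{Step 4: Analytic continuation.} Let $z$ and $w$ be as in Step 3. The map $(z',w')\mapsto\Phi^n_{z'}(w')$ is holomorphic and bounded on a ball of fixed radius around $(z,w)$. By Cauchy's estimates, there are $r_0,r_1>0$, independent of $(z,w)$, such that $\Phi^n_{z'}$ is a $\frac12$-contraction of the closed ball of radius $r_1$ around $w$ whenever $|z'-z|<r_0$. Its fixed point $w(z')$ is holomorphic in $z'$. If $r_0$ is small, $\Phi_{z'}(w(z'))$ lies in the same ball and is also fixed by $\Phi_{z'}^n$. Hence $w(z')$ is a fixed point of $\Phi_{z'}$, and the only one in the ball. For real $z'$ it is nonnegative, being a limit of iterates of $w$.

	For $z\notin[L,U]$, let $w^*_k(z)$ be the measure $F_z(s_k,2^ky)\,dy$ divided by its integral against $\chi$. The convex hull of $\{v/(v-z):v\in[L,U]\}$ does not contain $0$, so $w^*$ is a holomorphic map from $\mathbb C\setminus[L,U]$ to $\mathcal X$. It is a fixed point of $\Phi_z$ by \eqref{eq:lax}, and $w^*(L/2)$ is nonnegative. Starting from $z=L/2$ and moving to the right in steps of length $r_0/2$, the previous paragraph continues $w^*$ holomorphically to a neighborhood of $[L,U]$.

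	Consequently, for every $\phi\in C_c^\infty(\R)$ the function
	\[
		z\mapsto\la w_0^*(z),\phi\ra=\frac{\la F_z(0,\cdot),\phi\ra}{\la F_z(0,\cdot),\chi\ra}
	\]
	extends to an entire function. It tends to $\la1/\ell(0,\cdot),\phi\ra/\la1/\ell(0,\cdot),\chi\ra$ at infinity, so it is constant. Its value at $z=0$ is $\la1,\phi\ra/\la1,\chi\ra$. Since $\phi$ is arbitrary, $\ell(0,\cdot)$ is constant.
\end{proof}

The next lemma concerns the discrete scheme, linearized around a constant state. As we will see in Proposition~\ref{prp:gain}, $\mathsf t_j(\xi)$ is the response of the leverage function to a perturbation of frequency $\xi$ made $j$ steps earlier.

\begin{lemma}\label{lem:resolvent}
	Let $\nu$ be a probability measure on $[a_-,a_+]\subset(0,\infty)$ with mean $\bar a$. For $\xi\neq0$ put $\kappa\coloneqq h\xi^2/2$, and define $(\mathsf t_j)_{j\ge1}$ and $(\mathsf r_j)_{j\ge0}$ by
	\[
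		\mathsf t_j(\xi)\coloneqq-\widehat K(\eps\xi)\int\Bigl(1-\frac a{\bar a}\Bigr)\kappa ae^{-j\kappa a}\,\nu(da),\qquad
		\sum_{j\ge0}\mathsf r_j\zeta^j\coloneqq\Bigl(1-\sum_{j\ge1}\mathsf t_j\zeta^j\Bigr)^{-1}.
	\]
	Then, with constants depending only on $a_\pm$ and $K$,
	\[
		\sum_{j\ge0}e^{cj\kappa}|\partial_\xi^l\mathsf r_j(\xi)|\le C_l\bigl(\eps+|\xi|^{-1}\bigr)^l,\qquad l\in\N.
	\]
\end{lemma}

\begin{proof}
	The signed measure $(1-a/\bar a)\nu(da)$ has total mass $0$ and total variation at most $2\theta$, where $\theta\coloneqq1-a_-/a_+<1$. We have
	\[
		\sum_{j\ge1}\mathsf t_j\zeta^j=-\widehat K(\eps\xi)\int\Bigl(1-\frac a{\bar a}\Bigr)\frac{\kappa a\zeta}{e^{\kappa a}-\zeta}\,\nu(da).
	\]
	If $x>0$ and $|\zeta'|\le1$, then $\operatorname{Re}\frac{e^x-\zeta'}{x}\ge1$. Hence $\frac x{e^x-\zeta'}$ lies in the closed disc with center $\frac12$ and radius $\frac12$. Take $0<c<a_-/4$, $\zeta=e^{2c\kappa}\zeta'$ and $x=\kappa(a-2c)$. Then
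	\[
		\Bigl|\frac{\kappa a\zeta}{e^{\kappa a}-\zeta}-\frac{\zeta'}2\Bigr|
		\le\Bigl|\frac a{a-2c}\,\frac x{e^x-\zeta'}-\frac12\Bigr|\le\frac12+\frac{2c}{a_--2c}.
	\]
	Since $|\widehat K|\le1$, for small $c$ we get $|\sum_j\mathsf t_j\zeta^j|\le(1+\theta)/2<1$ on the disc $|\zeta|\le e^{2c\kappa}$. Parseval's identity on its boundary gives
	\[
		\sum_{j\ge1}e^{4cj\kappa}|\mathsf r_j|^2\le C\sum_{j\ge1}e^{4cj\kappa}|\mathsf t_j|^2\le C\kappa.
	\]
	As $\sum_{j\ge1}e^{-2cj\kappa}\le C/\kappa$, the Cauchy--Schwarz inequality proves the case $l=0$. Direct differentiation shows that $(\mathsf t_j)$ satisfies the asserted bound for every $l$. The general case follows by induction from $\partial_\xi\mathsf r=\mathsf r*\mathsf r*\partial_\xi\mathsf t$, because the weighted $\ell^1$ norm is submultiplicative under convolution in $j$.
\end{proof}

\section{Main Results - Regularity of the Scheme}\label{sec:3}
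There are no particles in this section. We study deterministic tables which approximately reproduce their own regression function. In Section~\ref{sec:4} we show that the particle method produces such a table with high probability.

Let $m$ be a table, and let $\Gamma_k(a,\cdot)$ be the Gaussian density with mean $-ah/2+\rho\sqrt a(W_{t_{k+1}}-W_{t_k})$ and variance $(1-\rho^2)ah$. Define $\F_{t_k}$-measurable random functions $p_k$ by
\begin{equation}\label{eq:p}
	p_0\coloneqq\varpi,\qquad p_{k+1}(x)\coloneqq\int p_k(y)\,\Gamma_k(\eta_k\ell_k(y),x-y)\,dy.
\end{equation}
By periodicity, $p_k$ is the conditional density of $X^m_{t_k}$ modulo $2R$ given $\F_T$. Therefore
\begin{align*}
	P_k(x)&\coloneqq\E[K_\eps^R(x-X^m_{t_k})]=(K_\eps*\E[p_k])(x),\\
	P^\eta_k(x)&\coloneqq\E[\eta_kK_\eps^R(x-X^m_{t_k})]=(K_\eps*\E[\eta_kp_k])(x).
\end{align*}

\begin{definition}
	A table is \emph{consistent} if $|m_kP_k-P_k^\eta|\le\delta^{2\alpha}(P_k+\varpi)$ at all nodes and for all $k$.
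\end{definition}

Consistent tables exist: define $m_k$ recursively by rounding down $P_k^\eta/P_k$ at the nodes. The main result of this section is the following.

\begin{theorem}\label{thm:holder}
	There are $\delta_0>0$ and $C$ such that, if $\delta\le\delta_0$, every consistent table satisfies $\max_k[\ell_k]_\alpha\le C$.
\end{theorem}

The proof examines the first step at which the seminorm exceeds a large threshold. We say that a table is \emph{$(r,n)$-regular} if $\delta\le r\le1$ and $[\ell_k]_\alpha\le r^{-\alpha}$ for all $k<n$. In this section, constants depend on $r$ only when this is indicated.

\subsection{Density Estimates}
The first lemma is a Schauder estimate, proved by freezing the coefficient over a short time as in Fournier and Printems \cite{FP}.

\begin{lemma}\label{lem:density}
	Let the table be $(r,n)$-regular, let $q\in[1,4]$, and put $D_q\coloneqq\max_{k\le n}\sup_x\|p_k(x)\|_q/\varpi(x)$. Then $D_q\le C/r$. Moreover, for $j,k\le n$ and $d\coloneqq|x-y|+|t_k-t_j|^{1/2}$,
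	\begin{align}
		\|p_k(x)-p_j(y)\|_q&\le CD_q(d/r)^\alpha e^{\Lambda|x-y|}\varpi(x),\label{eq:pholder}\\
		\|p_k'(x)\|_q&\le CD_q\,r^{-\alpha}h^{(\alpha-1)/2}\varpi(x).\label{eq:plip}
	\end{align}
\end{lemma}

\begin{proof}
	Write $D=D_q\ge1$. Let $S$ be the smallest constant which can replace $CD_q$ in \eqref{eq:pholder} when $j=k$. Let $\|\cdot\|_{q,j}$ be the essential supremum of the conditional $L^q$ norm given $\F_{t_j}$. We repeatedly use that $\|\xi\xi'\|_q\le\|\xi\|_q\|\xi'\|_{q,j}$ for $\F_{t_j}$-measurable $\xi$.

	\step{Step 1: One time step.} Uniformly in the relevant range of $a$,
	\[
		h^{-1/2}\|\Gamma_k(a,x)\|_{q,k}+\|\Gamma_k'(a,x)\|_{q,k}+\|\partial_a\Gamma_k'(a,x)\|_{q,k}\le Ch^{-1}e^{-cx^2/h}.
	\]
	By \eqref{eq:p}, it follows that $D$ and $S$ are finite. Differentiate \eqref{eq:p} and subtract the vanishing integral $\int p_k(x)\Gamma_k'(\eta_k\ell_k(x),x-y)\,dy$. This gives
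	\begin{equation}\label{eq:plip0}
		\|p_k'(x)\|_q\le C(S+D)\,r^{-\alpha}h^{(\alpha-1)/2}\varpi(x)
	\end{equation}
	for $1\le k\le n$. For $k=0$ the bound is immediate.

	\step{Step 2: Freezing.} Call $\phi$ an $(x,s)$-bump if it is supported in $[x-s,x+s]$ and $|\phi'|\le s^{-2}$. Let $s\le b\le2$, and let $j\le k\le n$ satisfy $t_k-t_j\le b^2$. Let $X^y$ be the value at $t_k$ of the Euler process started from $y$ at $t_j$, and put
	\[
		Y\coloneqq\sum_{i=j}^{k-1}\sqrt{\eta_i\ell_i(x)}\,(B_{t_{i+1}}-B_{t_i}),\qquad \varkappa(y)\coloneqq\E[\phi(y+Y)\,|\,\F_T].
	\]
	Given $\F_{t_j}$, both $X^y-y$ and $Y$ are sub-Gaussian at scale $b$. The Burkholder--Davis--Gundy inequality gives $\|X^y-y-Y\|_{2q,j}\le Cb((b+|x-y|)/r)^\alpha$. Hence
	\[
		\|\phi(X^y)-\phi(y+Y)\|_{q,j}\le Cs^{-2}b\,(b/r)^\alpha e^{-c(x-y)^2/b^2}.
	\]
	Since $\la p_k,\phi\ra=\int p_j(y)\E[\phi(X^y)\,|\,\F_T]\,dy$, we obtain
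	\begin{equation}\label{eq:freeze}
		\|\la p_k,\phi\ra-\la p_j,\varkappa\ra\|_q\le CD(b/s)^2(b/r)^\alpha\varpi(x).
	\end{equation}
	Note that $\int\varkappa=\int\phi$. Given $\F_T$, the variable $Y$ is Gaussian with variance comparable to $t_k-t_j$, because $|\rho|<1$. So if $t_k-t_j\ge b^2/4$, then
	\begin{equation}\label{eq:kernel}
		\|\varkappa(y)\|_{q,j}\le Cb^{-1}e^{-c(x-y)^2/b^2},
	\end{equation}
	with an additional factor $s/b$ when $\int\phi=0$.

	\step{Step 3: Absorption.} Let $A\ge1$. We claim that every $(x,s)$-bump with $\int\phi=0$ and $s\le2$ satisfies
	\begin{equation}\label{eq:bump}
		\|\la p_k,\phi\ra\|_q\le(CA^{\alpha-1}S+C_AD)(s/r)^\alpha\varpi(x).
	\end{equation}
	This is trivial if $As>1$, and it follows from \eqref{eq:plip0} if $As<\sqrt h$. Otherwise we use \eqref{eq:freeze} with $b=2As$. If $t_k\ge A^2s^2$, take the largest $j$ with $t_k-t_j\ge A^2s^2$. Then \eqref{eq:kernel} bounds $\la p_j,\varkappa\ra=\la p_j-p_j(x),\varkappa\ra$ in $L^q$ by $CS(s/b)(b/r)^\alpha\varpi(x)$. If $t_k<A^2s^2$, take $j=0$. Then $\|\la\varpi,\varkappa\ra\|_q\le Cs\varpi(x)$, since $\log\varpi$ is Lipschitz. This proves \eqref{eq:bump}.

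	Let $\phi_{x,s}$ be a standard mollifier with center $x$ and radius $s\le 1$. The functions $\phi_{x,s}-\phi_{x,s/2}$, and $\phi_{x,s}-\phi_{y,s}$ for $|x-y|\le s$, are bounded multiples of $(x,2s)$-bumps with integral zero. Summing \eqref{eq:bump} over dyadic scales gives $S\le CA^{\alpha-1}S+C_AD$. For large $A$ this yields $S\le CD$, which proves \eqref{eq:plip} and the case $j=k$ of \eqref{eq:pholder}.

	For $j<k$ we may assume $t_k-t_j\le1$, and we apply \eqref{eq:freeze} and \eqref{eq:kernel} to $\phi_{x,s}$ with $s=b=\sqrt{t_k-t_j}$. Finally, Minkowski's inequality and the Gaussian tails of the Euler process give $\|\int_{x-1}^{x+1}p_k\|_q\le C\varpi(x)$. Comparing $p_k(x)$ with $\la p_k,\phi_{x,s}\ra$, we get $D\le C/s+CD(s/r)^\alpha$. Taking $s$ to be a small multiple of $r$ gives $D\le C/r$.
\end{proof}

The bound $D_1\le C/r$ is too weak for a blow-up argument. Consistency improves it, because it forces $\E[p_k]$ to be close to the density of the local volatility model. Let $u$ be the periodic solution of
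\[
	\partial_tu=\tfrac12(\partial_x^2+\partial_x)(\sigma_R^2u),\qquad u(0,\cdot)=\varpi.
\]
Since $\sigma_R$ is Lipschitz in $x$, this is an equation in divergence form with bounded coefficients. By the two-sided Gaussian bounds and the H\"older estimates for such equations \cite{Aronson,LSU}, we have $c_0\varpi\le u\le C\varpi$, and $\log u$ is uniformly continuous on $[0,T]\times\R$. Both statements are uniform in $R$.

\begin{lemma}\label{lem:marginal}
	For every $r\in(0,1]$ there is $\delta(r)\in(0,r^2]$ with the following property. If $\delta\le\delta(r)$ and the table is consistent and $(r,n)$-regular, then
	\begin{equation}\label{eq:calib}
		\bigl|\E\bigl[(\eta_k\ell_k-\sigma_R^2(t_k,\cdot))p_k\bigr]\bigr|\le C_r\delta^\alpha\varpi,\qquad k<n,
	\end{equation}
	and for $j,k\le n$, with $d$ as in Lemma~\ref{lem:density},
	\begin{gather}
		|\E[p_k]-u(t_k,\cdot)|\le\tfrac12c_0r\varpi,\qquad c\varpi\le\E[p_k]\le C\varpi,\qquad \E[\Xi p_k]\le Cr^{-H}\varpi,\label{eq:mean}\\
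		|\ell_k'|\le Cr^{-\alpha}\delta^{\alpha-1},\qquad \bigl|\ell_k-\sigma_R^2(t_k,\cdot)P_k/P^\eta_k\bigr|\le Cr^{-\alpha}\delta^{2\alpha},\label{eq:llip}\\
		|\ell_k(x)-\ell_j(y)|\le C((d+\delta)/r)^\alpha.\label{eq:lholder}
	\end{gather}
\end{lemma}

\begin{proof}
	By consistency and Lemma~\ref{lem:density}, $|\ell_kP_k^\eta-\sigma_R^2P_k|\le C_r\delta^{2\alpha}\varpi$ at the nodes. For $k<n$, moving from a node to a neighboring point and removing $K_\eps$ costs at most $C_r\delta^\alpha\varpi$. This proves \eqref{eq:calib}.

	Let $g$ solve $\partial_tg+\frac12\sigma_R^2(g''-g')=0$ with $g(t_k,\cdot)=\phi_{x,s}$. By the Schauder estimates \cite{LSU}, the derivatives $\partial_tg$, $g'$ and $g''$ have parabolic $\frac12$-H\"older norms at most $C_se^{-c(x-y)^2}$ near $y$. It\^o's formula gives, for $i<k$,
	\[
		\la\E[p_{i+1}],g(t_{i+1})\ra-\la\E[p_i],g(t_i)\ra
		=\tfrac h2\bigl\la\E[(\eta_i\ell_i-\sigma_R^2)p_i],(g''-g')(t_i)\bigr\ra+O\bigl(C_{r,s}h^{5/4}\varpi(x)\bigr).
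	\]
	Summing over $i$ and using \eqref{eq:calib}, we see that $\la\E[p_k]-u(t_k,\cdot),\phi_{x,s}\ra/\varpi(x)$ tends to $0$ with $\delta$, uniformly in $k$, $x$ and the table. By \eqref{eq:pholder} and the uniform continuity of $\log u$, the first bound in \eqref{eq:mean} follows by choosing first $s$ and then $\delta(r)$ small. It implies the second, so $D_1\le C$. For the third, let $1/q=1-H/2$. Then $\|p_k\|_q\le\|p_k\|_1^{1-H}\|p_k\|_2^H\le Cr^{-H}\varpi$, and we apply H\"older's inequality.

	Now \eqref{eq:pholder} and $\int K'=0$ bound the derivatives of $P_k$ and $P_k^\eta$ by $Cr^{-\alpha}\eps^{\alpha-1}\varpi$, while \eqref{eq:plip} bounds them by $Cr^{-\alpha}h^{(\alpha-1)/2}\varpi$. So $P_k^\eta/P_k$ is Lipschitz with constant $Cr^{-\alpha}\delta^{\alpha-1}$. It differs from $m_k$ by at most $C\delta^{2\alpha}$ at the nodes, whose spacing is $\delta^{1+\alpha}$. This gives \eqref{eq:llip}. Finally, \eqref{eq:lholder} is trivial for $d>r$. For $d\le r$ it follows from \eqref{eq:llip}, \eqref{eq:pholder} and \eqref{eq:mean}, because $r^{-H}d^{2H}\le(d/r)^\alpha$.
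\end{proof}

\subsection{H\"older Estimates}
We next show that H\"older continuity of the leverage function improves itself, in a way that respects scaling.

\begin{proposition}\label{prp:gain}
	There is $\beta\in(\alpha,1)$ such that every consistent $(r,n)$-regular table with $\delta\le\delta(r)$ satisfies $[\ell_n]_\beta\le Cr^{-\beta}$.
\end{proposition}

\begin{proof}
	We divide the proof into four steps.

	\step{Step 1: Reductions.} Measure space in units of $r$ and time in units of $r^2$. Thus $\eps$, $\sqrt h$ and $\delta$ are divided by $r$, the variable $\Xi$ is multiplied by $r^{2H}$, and the drift in \eqref{eq:euler} is multiplied by $r\le1$. The moduli of continuity of $\sigma_R$ and $\log\varpi$ only improve. In these units \eqref{eq:pholder} for $q=1$, the last two bounds of \eqref{eq:mean}, \eqref{eq:llip} and \eqref{eq:lholder} hold with $r=1$ and $D_1\le C$. These are the only estimates we use. Put
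	\[
		\beta_0\coloneqq\min\{2\alpha,2H\}\le1,\qquad \gamma\coloneqq(\beta_0-\alpha)/13,\qquad\beta\coloneqq\alpha+\gamma(1-\alpha).
	\]
	Let $\psi$ be a Schwartz function with $\widehat\psi$ supported in $\{1/2\le|\xi|\le2\}$, and let $\psi_s\coloneqq s^{-1}\psi(\cdot/s)$. By the Littlewood--Paley characterization of H\"older spaces, it suffices to show $|\psi_s*\ell_n|\le Cs^\beta$ for $s\le1$. If $s^{1-\gamma}\le\delta$, then \eqref{eq:llip} gives the bound $Cs\delta^{\alpha-1}\le Cs^\beta$. We therefore assume $\delta\le s^{1-\gamma}$, and set $b\coloneqq s^{1-2\gamma}$.

	After a translation, we estimate $\psi_s*\ell_n$ at $x=0$. We multiply $\varpi$ and all $p_k$ by a constant so that $\pi\coloneqq p_n(0)$ has mean $1$. Let $i_0$ be the largest index with $t_n-t_{i_0}\ge b^2$, or $i_0\coloneqq0$ if there is none. Then $t_n-t_{i_0}\le2b^2$. Define
	\[
		\ell_*\coloneqq\frac{\sigma_R^2(t_n,0)}{\E[\eta_{i_0}\pi]},\qquad a\coloneqq\eta_{i_0}\ell_*,\qquad \Theta\coloneqq1-\frac a{\E[a\pi]},\qquad\lambda_k\coloneqq\frac{\ell_k}{\ell_*}-1.
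	\]
	The variables $a$ and $\Theta$ are bounded and $\F_{t_{i_0}}$-measurable, and $\E[\Theta\pi]=0$.

	\step{Step 2: Linearizing the regression.} Let $i_0\le k\le n$ and $|x|\le b$. By \eqref{eq:mean}, replacing $\eta_k$ by $\eta_{i_0}$ in $P_k^\eta(x)$ costs $O(b^{2H})$. So \eqref{eq:llip} gives
	\[
		\lambda_k(x)=\frac{\E[\eta_{i_0}\pi]}{(K_\eps*\E[\eta_{i_0}p_k])(x)}\,(K_\eps*\E[\Theta p_k])(x)+O(b^{\beta_0}).
	\]
	By \eqref{eq:pholder}, the first factor is $1+O(b^\alpha)$ and the second is $O(b^\alpha)$. Thus
	\begin{equation}\label{eq:linreg}
		\lambda_k(x)=(K_\eps*\E[\Theta p_k])(x)+O(b^{\beta_0}).
	\end{equation}
	Together with \eqref{eq:lholder}, this also shows that $|\lambda_k(y)|\le C(b+|y|)^\alpha$ for all $y$.

	\step{Step 3: Linearizing the dynamics.} Let $\phi$ be supported in $[-b,b]$, with $|\phi^{(l)}|\le s^{-1-l}$ for $l\le4$. For $i_0\le i\le k$ put $f_i\coloneqq G_{(t_k-t_i)a}*K_\eps(-\cdot)*\phi$. Then $|f_i^{(l)}(y)|\le Cs^{-1-l}e^{-cy^2/b^2}$. Write $a_i(y)\coloneqq\eta_i\ell_i(y)$. Conditioning on $\F_{t_i}$ in \eqref{eq:p} gives, for $i<k$,
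	\[
		\E[\Theta\la p_{i+1},f_{i+1}\ra]=\E\Bigl[\Theta\int p_i(y)\,(G_{ha_i(y)}*f_{i+1})\bigl(y-\tfrac r2ha_i(y)\bigr)\,dy\Bigr].
	\]
	We expand around the variance $ha$ and zero drift. The last factor in the integral equals
	\[
		f_i(y)+\tfrac h2(a_i(y)-a)f_i''(y)+O\bigl((h^2s^{-5}|a_i(y)-a|^2+hs^{-2})e^{-cy^2/b^2}\bigr).
	\]
	We have $a_i(y)-a=a\lambda_i(y)+O(|\eta_i-\eta_{i_0}|)$. By \eqref{eq:pholder} and \eqref{eq:mean},
	\[
		\E\bigl|(a_i(y)-a)p_i(y)-a\lambda_i(y)\pi\bigr|+\E\bigl[|a_i(y)-a|^2p_i(y)\bigr]\le C(b+|y|)^{\beta_0}e^{C|y|}.
	\]
	Since $h\le b^2$, it follows that
	\[
		\E[\Theta\la p_{i+1},f_{i+1}\ra]-\E[\Theta\la p_i,f_i\ra]=\tfrac h2\E[\Theta\pi a\la\lambda_i,f_i''\ra]+O(hs^{-5}b^{3+\beta_0}).
	\]
	There are at most $2b^2/h$ values of $i$, and $(b/s)^5b^{\beta_0}\le s^{\beta_0-12\gamma}\le s^\beta$. Define
	\[
		T_j\coloneqq\tfrac h2K_\eps*\E[\Theta\pi aG''_{jha}],\qquad d_k\coloneqq\lambda_k-\sum_{i=i_0}^{k-1}T_{k-i}*\lambda_i.
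	\]
	Summing over $i$ and using \eqref{eq:linreg}, we obtain
	\begin{equation}\label{eq:volterra}
		\la d_k,\phi\ra=\E[\Theta\la p_{i_0},f_{i_0}\ra]+O(s^\beta).
	\end{equation}

	\step{Step 4: Inversion.} The Fourier transform of $T_j$ is the function $\mathsf t_j$ of Lemma~\ref{lem:resolvent}, where $\nu$ is the law of $a$ under $\pi\,d\Pb$. Define $\phi_j$ by $\widehat\phi_j(\xi)\coloneqq\widehat\psi(s\xi)\mathsf r_j(\xi)$. By the definition of $\mathsf r_j$,
	\begin{equation}\label{eq:invert}
		(\psi_s*\lambda_n)(0)=\sum_{j=0}^{n-i_0}\la d_{n-j},\phi_j(-\cdot)\ra.
	\end{equation}
	Fix an integer $M\ge20/\gamma$. Since $s+\eps\le2s^{1-\gamma}$, Lemma~\ref{lem:resolvent} and Fourier inversion provide numbers $\omega_j\ge0$ with $\sum_j\omega_j\le C$ such that $\int|\widehat\phi_j|\le\omega_j/s$ and
	\[
		|\phi_j^{(l)}(x)|\le\omega_j\,e^{-cjh/s^2}s^{-1-l}\bigl(1+|x|/s^{1-\gamma}\bigr)^{-M},\qquad l\le4.
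	\]
	Split $\phi_j(-\cdot)$ smoothly into a part $\phi$ supported in $[-b,b]$ and a remainder supported in $\{|x|\ge b/2\}$. The remainder and its second derivative are $O(\omega_js^{10})$ in both $L^1$ and $L^\infty$. As the $\lambda_i$ are bounded, the remainder contributes $O(\omega_js^{10})$ to \eqref{eq:invert}.

	We apply \eqref{eq:volterra} to $\phi/(C\omega_j)$ with $k=n-j$. It remains to check that $\E[\Theta\la p_{i_0},f_{i_0}\ra]=O(\omega_js^\beta)$, where $f_{i_0}$ is built from $\phi$.

	If $i_0=0$, then $p_0(y)=\varpi(0)+O(|y|e^{\Lambda|y|})$. Also $\int f_0=\int\phi=O(\omega_js^{10})$, because $\int\phi_j=0$. So the term is $O(\omega_jb^2/s)=O(\omega_js^\beta)$.

	If $i_0>0$, then either $jh\ge b^2/2$ or $t_k-t_{i_0}\ge b^2/2$. In the first case $e^{-cjh/s^2}$ is smaller than every power of $s$. In the second case the same is true of $\widehat G_{(t_k-t_{i_0})a}$ on the support of $\widehat\phi_j$. In both cases $|f_{i_0}(y)|\le C\omega_j\min\{s^{10},s^{-1}e^{-cy^2/b^2}\}$, which suffices. Summing over $j$ completes the proof.
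\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:holder}]
	Suppose that the theorem is false. Then, along a sequence $r\to0$, there are consistent tables with $\delta\le\delta(r)$ and a first index $n$ for which $[\ell_n]_\alpha>r^{-\alpha}$. These tables are $(r,n)$-regular. Choose $x_*$ and $y_*$ with
	\[
		|\ell_n(x_*)-\ell_n(y_*)|>(|x_*-y_*|/r)^\alpha.
	\]
	Boundedness of $\ell_n$ gives $|x_*-y_*|\le Cr$, and Proposition~\ref{prp:gain} gives $|x_*-y_*|\ge cr$. Hence $\ell_n$ oscillates by at least $c$ on $[x_*-Cr,x_*+Cr]$.

	For $t\le0$ let $k(t)\coloneqq\lfloor(t_n+r^2t)^+/h\rfloor$, and define
	\[
		\ell^r(t,x)\coloneqq\ell_{k(t)}(x_*+rx),\qquad
		p^r(t,x)\coloneqq\frac{p_{k(t)}(x_*+rx)}{u(t_n,x_*)},\qquad
		\nu^r_{t,x}(f)\coloneqq\E[f(\eta_{k(t)})p^r(t,x)].
	\]
	Recall that $\delta/r\le r$. By \eqref{eq:mean}, locally uniformly in all variables,
	\begin{equation}\label{eq:limitfrozen}
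		\E[p^r(t,x)]\to1,\qquad\E\bigl[|\eta_{k(t')}-\eta_{k(t'')}|\,p^r(t,x)\bigr]\le Cr^H\to0.
	\end{equation}
	We apply the Arzel\`a--Ascoli theorem, using \eqref{eq:pholder}, \eqref{eq:lholder} and \eqref{eq:limitfrozen}. Along a subsequence, $\ell^r\to\ell$ and $\nu^r(f)\to\nu(f)$ locally uniformly for all Lipschitz $f$. Here $\ell$ is H\"older continuous and $(\nu_{t,x})$ is a weakly continuous family of probability measures. By \eqref{eq:llip}, $\ell\,\nu(v)$ equals the constant $\lim\sigma_R^2(t_n,x_*)$.

	We may assume that $-t_n/r^2\to t_*\in[-\infty,0]$. Let $t_*<t'<t''\le0$, let $f$ be smooth, and let $\phi\in C_c^\infty(\R)$. Taylor's formula in each Euler step gives
	\[
		\E\bigl[f(\eta_{k(t')})\la p^r(t'')-p^r(t'),\phi\ra\bigr]
		=\tfrac12\int_{t'}^{t''}\E\bigl[f(\eta_{k(t')})\eta_{k(t)}\la\ell^r(t)p^r(t),\phi''\ra\bigr]\,dt+o(1).
	\]
	By \eqref{eq:limitfrozen}, the limit satisfies \eqref{eq:frozen} for $t>t_*$. For $t\le t_*$ it does not depend on $(t,x)$, because $p_0=\varpi$. By continuity, \eqref{eq:frozen} holds for all $t<0$. Theorem~\ref{thm:liouville} now says that $\ell(0,\cdot)$ is constant, which contradicts the lower bound on the oscillation.
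\end{proof}

From now on we fix a value of $r$ for which Theorem~\ref{thm:holder} gives $\max_k[\ell_k]_\alpha\le r^{-\alpha}$. For small $\delta$, Lemmas~\ref{lem:density} and~\ref{lem:marginal} then apply to every consistent table with $n=\bar n$.

\section{Main Results - Convergence of the Particle Method}\label{sec:4}
By a \emph{smooth payoff} we mean a functional
\[
	\Psi(X,\eta)=f(X_{s_1},\dots,X_{s_l},\eta_{s_1},\dots,\eta_{s_l}),\qquad 0\le s_1<\dots<s_l\le T,\quad f\in C_c^\infty(\R^{2l}).
\]
Recall that $\delta=\eps+\sqrt h$. Our main theorem is as follows.

\begin{theorem}\label{thm:main}
	Let Assumption~\ref{asm} hold.
	\begin{enumerate}[label=(\roman*), nosep]
		\item Equation \eqref{eq:LSV} has a solution $(X,\ell)$. The function $\ell$ is unique up to Lebesgue-null sets, and the law of $(X,\eta,W)$ is unique. A version of $\ell$ is $\alpha$-H\"older in $x$ and $\alpha/2$-H\"older in $t$ for every $\alpha\in(0,2H)$.
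		\item Fix $\alpha\in(0,2H)$, a compact interval $I$ and a smooth payoff $\Psi$. There are $\delta_0>0$ and $C$ with the following property. If $\delta\le\delta_0$ and
		\begin{equation}\label{eq:N}
			Nh\eps\ge\delta^{-1-(6+\Lambda/\mu)\alpha},
		\end{equation}
		then, with probability at least $1-e^{-1/\delta}$, the particle method satisfies $\sup_t[\ell^N(t,\cdot)]_\alpha\le C$ and
		\[
			\|\ell^N-\ell\|_{L^2([0,T]\times I)}+\biggl|\frac1N\sum_{i=1}^N\Psi(X^i,\eta^i)-\E[\Psi(X,\eta)]\biggr|\le C\delta^\alpha.
		\]
	\end{enumerate}
\end{theorem}

For example, take $\eps$ of order $N^{-1/5}$ and $h$ of order $\eps^2$. Then $Nh\eps$ is of order $\delta^{-2}$, so \eqref{eq:N} holds for large $N$ whenever $\alpha<1/(6+\Lambda/\mu)$.

The proof rests on a stability estimate. It compares a consistent table with an arbitrary solution and uses regularity of the table only.

\begin{proposition}\label{prp:stability}
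	Let $(X,\ell)$ be a solution of \eqref{eq:LSV}, and let $I$ and $\Psi$ be as above. For $\delta$ small enough, every consistent table $m$ satisfies
	\[
		\|\ell^m-\ell\|_{L^2([0,T]\times I)}+\bigl\|\E[\Psi(X^m,\eta)\,|\,\F_T]-\E[\Psi(X,\eta)\,|\,\F_T]\bigr\|_2\le C\delta^\alpha.
	\]
\end{proposition}

\begin{proof}
	We divide the proof into five steps.

	\step{Step 1: An energy inequality.} Consider a process with dynamics $-\frac12a_t\,dt+\sqrt{a_t}\,dB_t$ in the setting of Definition~\ref{def:solution}~(i). Let $p_t$, $q_t$ and $z_t$ be its conditional laws given $\F_T$, weighted by $1$, $a_t$ and $\sqrt{a_t}$ respectively. By immersion they are $\mathbb F$-adapted. Conditioning It\^o's formula on $\F_T$ removes the $dZ$ integral, and gives
	\begin{equation}\label{eq:spde}
		dp=\tfrac12(q''+q')\,dt-\rho z'\,dW.
	\end{equation}
	Write $\widetilde f(x)\coloneqq f(x)/\cosh(\mu x)$. Let $(p,q,z)$ be any solution of the linear relation \eqref{eq:spde} with $\widetilde p,\widetilde q,\widetilde z\in L^2(\Omega\times[0,T]\times\R)$. Choose $A$ so large that $\rho_1\coloneqq|\rho|(1+\mu/A)<1$, and let $Y\coloneqq(A+\partial_x)^{-1}\widetilde p$. Then $\|Y\|$ is equivalent to the $H^{-1}$ norm of $\widetilde p$, and
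	\begin{equation}\label{eq:Y}
		Y'=\widetilde p-AY,\qquad dY=(\tfrac12\widetilde q\,'+\mathcal K_1\widetilde q)\,dt+\mathcal K_2\widetilde z\,dW.
	\end{equation}
	Here $\mathcal K_1$ and $\mathcal K_2$ are deterministic bounded operators on $L^2(\R)$, and $\mathcal K_2$ has norm at most $\rho_1$. It\^o's formula for the squared norm \cite{KR} gives
	\begin{equation}\label{eq:energy0}
		\frac d{dt}\E\|Y\|^2\le\E\bigl[-\la\widetilde p,\widetilde q\ra+\rho_1^2\|\widetilde z\|^2+C\|Y\|\|\widetilde q\|\bigr].
	\end{equation}
	In particular, if $\widetilde q=a\widetilde p+e_1$ and $\widetilde z=\sqrt a\,\widetilde p+e_2$ for a measurable random field with $c\le a\le C$, then
	\begin{equation}\label{eq:energy}
		\frac d{dt}\E\|Y\|^2+c\,\E\|\widetilde p\|^2\le C\,\E\bigl[\|Y\|^2+\|e_1\|^2+\|e_2\|^2\bigr].
	\end{equation}
	The same holds, without $e_2$, for the equation with no noise.

	\step{Step 2: The two conditional laws.} Let $(p,q,z)$ be the measures associated with $X$. Their convolutions with a Gaussian kernel solve \eqref{eq:spde}, and satisfy $z^2\le pq$ and $cp\le q\le Cp$. So \eqref{eq:energy0} bounds their weighted $L^2$ norms uniformly in the width of the kernel. Hence $p$ has a density with $\widetilde p\in L^2(\Omega\times[0,T]\times\R)$, and
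	\[
		q=\eta\ell p,\qquad z=\sqrt{\eta\ell}\,p,\qquad\E[q]=\sigma^2\E[p].
	\]

	Let $(p^\circ,q^\circ,z^\circ)$ be associated with the Euler process of $m$, with its starting point integrated against $\varpi(y)\,dy$. For $t\in(t_k,t_{k+1})$, these functions are given by \eqref{eq:p} with a step of length $t-t_k$ and the appropriate weight. Note that $|\eta_k\ell_k(y)-\eta_t\ell_k(x)|\le C(|x-y|^\alpha+\Xi h^H)$. Lemma~\ref{lem:density} with $q=4$ therefore gives, pointwise in $(t,x)$, the bounds $\|p_t^\circ\|_4\le C\varpi$ and
	\begin{equation}\label{eq:reference}
		\|p_t^\circ-p_k\|_2+\|q_t^\circ-\eta_t\ell^mp_t^\circ\|_2+\bigl\|z_t^\circ-\sqrt{\eta_t\ell^m}\,p_t^\circ\bigr\|_2\le C\delta^\alpha\varpi.
	\end{equation}

	Set $w\coloneqq\widetilde p-\widetilde p^{\,\circ}$, $y\coloneqq\widetilde q-\widetilde q^{\,\circ}$ and $\lambda\coloneqq\widetilde\varpi\,(\ell-\ell^m)$. Let $Y\coloneqq(A+\partial_x)^{-1}w$ and $\mathcal E(t)\coloneqq\E\|Y_t\|^2$. By \eqref{eq:varpi}, $\mathcal E(0)\le C\delta^{2\alpha}$. By \eqref{eq:reference},
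	\begin{equation}\label{eq:y}
		y=\eta\,(\ell w+\lambda p^\circ/\varpi)+e,\qquad\E\|e_t\|^2\le C\delta^{2\alpha}.
	\end{equation}
	Similarly, $\E\|\widetilde z-\widetilde z^{\,\circ}-\sqrt{\eta\ell}\,w\|^2\le C(\|\lambda\|^2+\delta^{2\alpha})$, since $\lambda$ is deterministic. Thus \eqref{eq:energy} gives
	\begin{equation}\label{eq:E1}
		\frac{d\mathcal E}{dt}+c\,\E\|w\|^2\le C(\mathcal E+\|\lambda\|^2+\delta^{2\alpha}).
	\end{equation}
	Let $\bar w\coloneqq\E[w]$ and $\bar y\coloneqq\E[y]$. By \eqref{eq:calib}, \eqref{eq:reference} and the choice of $R$, we have $\|\bar y-\sigma^2\bar w\|\le C\delta^\alpha$. The noiseless version of \eqref{eq:energy} gives
	\begin{equation}\label{eq:E2}
		\int_0^T(\|\bar w\|^2+\|\bar y\|^2)\,dt\le C\delta^{2\alpha}.
	\end{equation}

	\step{Step 3: Sorting by the value of the factor.} The constant in front of $\|\lambda\|^2$ in \eqref{eq:E1} is not small, so we need a separate estimate for $\lambda$. We choose constants $\kappa\in(0,1)$, $J\in\N$ and $\tau>0$, in this order, and work on a time interval $[\tau_0,\tau_0+\tau]$. Divide $[L,U]$ into $J$ intervals of equal length with midpoints $v_j$. Let $\Omega_j$ be the event that $\eta_{\tau_0}$ lies in the $j$-th interval, and put $\mu_j\coloneqq\Pb(\Omega_j)+1/J$. Define
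	\[
		w_j\coloneqq\E[w;\Omega_j],\quad y_j\coloneqq\E[y;\Omega_j],\quad Y_j\coloneqq\E[Y;\Omega_j],\quad\pi_j\coloneqq\E[p^\circ;\Omega_j]/\varpi.
	\]
	We have $\E[(\eta_t-v_j)^2;\Omega_j]\le C\iota\mu_j$, where $\iota\coloneqq J^{-2}+J\tau^{2H}$. By \eqref{eq:y} and the Cauchy--Schwarz inequality,
	\begin{equation}\label{eq:yj}
		y_j=v_j(\ell w_j+\lambda\pi_j)+e_j,\qquad\sum_j\frac{\|e_j\|^2}{\mu_j}\le C\iota\,(\E\|w\|^2+\|\lambda\|^2)+C\delta^{2\alpha}.
	\end{equation}
	By \eqref{eq:pholder}, \eqref{eq:mean} and \eqref{eq:reference}, we have $c\le\sum_j\pi_j\le C$ and
	\[
		|\pi_j(t,x)-\pi_j(t',x')|\le C(|x-x'|+|t-t'|^{1/2}+\delta)^\alpha.
	\]
	Mollify $\pi_j(\tau_0,\cdot)$ and add $2\kappa\mu_j$. If $\tau$ and $\delta$ are small in terms of $\kappa$ and $J$, this produces time-independent functions $\theta_j$ with $|\theta_j'|\le C_{\kappa,J}$ and
	\[
		\kappa\mu_j\le\theta_j-\pi_j\le3\kappa\mu_j\qquad\text{on }[\tau_0,\tau_0+\tau]\times\R.
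	\]

	Put $Q\coloneqq\sum_jy_j^2/\theta_j$ and $Q_0\coloneqq\sum_je_j^2/\theta_j+\bar w^2+\bar y^2$. Dividing the identity in \eqref{eq:yj} by $v_j$ and summing over $j$ gives $\lambda^2\le C(Q+Q_0)$. The same identity also gives
	\[
		\ell\sum_j\frac{y_jw_j}{\theta_j}=\sum_j\frac{y_j(y_j-e_j)}{v_j\theta_j}-\lambda\bar y+\lambda\sum_jy_j\frac{\theta_j-\pi_j}{\theta_j}.
	\]
	Since $\sum_j(\theta_j-\pi_j)^2/\theta_j\le6\kappa$, the last term is at most $|\lambda|\sqrt{6\kappa Q}$ in absolute value. We now fix $\kappa$ so small that
	\begin{equation}\label{eq:coercive}
		\sum_j\frac{y_jw_j}{\theta_j}\ge c(Q+\lambda^2)-CQ_0.
	\end{equation}
	Neither $\kappa$ nor the constants in \eqref{eq:yj} and \eqref{eq:coercive} depend on $J$ or $\tau$.

	\step{Step 4: Closing the estimate.} As $\Omega_j\in\F_{\tau_0}$, the noise disappears from \eqref{eq:Y} when we average over $\Omega_j$. Thus $Y_j'=w_j-AY_j$ and $\partial_tY_j=\frac12y_j'+\mathcal K_1y_j$, so
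	\[
		\frac d{dt}\sum_j\int\frac{Y_j^2}{\theta_j}\,dx\le-\int\sum_j\frac{y_jw_j}{\theta_j}\,dx+C_J\,\mathcal E^{1/2}\Bigl(\int Q\,dx\Bigr)^{1/2}.
	\]
	Let $\mathcal R(t)\coloneqq\mathcal E(\tau_0)+\int_{\tau_0}^t\mathcal E+\delta^{2\alpha}$. Integrating in time and using \eqref{eq:coercive}, \eqref{eq:yj} and \eqref{eq:E2}, we find
	\[
		\int_{\tau_0}^t\|\lambda\|^2\le C\iota\int_{\tau_0}^t(\E\|w\|^2+\|\lambda\|^2)+C_J\mathcal R(t).
	\]
	On the other hand, \eqref{eq:E1} gives $\mathcal E(t)+\int_{\tau_0}^t\E\|w\|^2\le C\int_{\tau_0}^t\|\lambda\|^2+C\mathcal R(t)$. We choose $J$ large and then $\tau$ small, so that the term containing $\iota$ can be absorbed. Then $\mathcal E(t)+\int_{\tau_0}^t\|\lambda\|^2\le C\mathcal R(t)$. Gr\"onwall's lemma, applied on finitely many consecutive intervals, yields
	\begin{equation}\label{eq:lambda}
		\int_0^T\|\lambda\|^2\,dt\le C\delta^{2\alpha}.
	\end{equation}
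	Since $\widetilde\varpi\ge\widetilde u_0\ge c$ on $I$, this proves the bound on $\ell^m-\ell$.

	\step{Step 5: Several dates.} Fix $\xi\in\R^l$. For both processes, insert into the conditional laws at time $t$ the further weight $\prod_{s_j\le t}e^{\mathrm i\xi_jx_j}$, where $x_j$ is the position at time $s_j$. Between the dates, the weighted measures still satisfy \eqref{eq:spde}, and they are dominated by the unweighted ones. The bounds on the last two terms of \eqref{eq:reference} also persist, since they were obtained by taking absolute values inside the integral. At the date $s_j$, both measures are multiplied by $e^{\mathrm i\xi_jx}$, which is an operator of norm at most $C(1+|\xi_j|)$ on $H^{-1}$.

	We apply \eqref{eq:energy} to real and imaginary parts on each interval between dates, and use \eqref{eq:lambda}. The difference of the weighted measures at time $s_l$, divided by $\cosh(\mu x)$, then has norm at most $C(1+|\xi|)^l\delta^\alpha$ in $L^2(\Omega;H^{-1})$. Write $f=\chi(x_l)f$ with $\chi\in C_c^\infty(\R)$, and expand the second factor as a Fourier integral. Since $\eta$ is $\F_T$-measurable, this gives the required bound for the Euler process started from $\varpi(y)\,dy$. Replacing $\varpi$ by $u_0$ costs at most $C\int(\varpi-u_0)(y)e^{-cy^2}dy\le C\delta^\alpha$.
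\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
	We divide the proof into three steps.

	\step{Step 1: Existence.} Take consistent tables $m$ along a sequence with $\delta\to0$. By \eqref{eq:lholder}, a subsequence of $\ell^m$ converges locally uniformly to a function $\ell$ with the asserted H\"older regularity. The coefficients in \eqref{eq:euler} are bounded. So, along a further subsequence, $(X^m,\eta,W,Z)$ converges in law to some $(X,\eta,W,Z)$. By the stability of stochastic integrals \cite{KP}, $X$ satisfies the SDE in \eqref{eq:LSV}.

	Let $\mathbb G$ be generated by the limit. The increments of $Z$ after $t$ are independent of $(X^m_{\cdot\wedge t},Z_{\cdot\wedge t},\eta,W)$, and independence passes to the limit. Immersion amounts to the identities
	\[
		\E\bigl[g(X_{\cdot\wedge t},Z_{\cdot\wedge t})(\zeta-\E[\zeta\,|\,\F_t])\bigr]=0
	\]
	for bounded continuous $g$ and bounded $\F_T$-measurable $\zeta$. These hold for $X^m$. They pass to the limit because the law of $(\eta,W)$ is fixed, so that bounded measurable functions of $(\eta,W)$ can be approximated in $L^1$ by continuous ones. Finally, \eqref{eq:calib} and \eqref{eq:varpi} give $\E[(\eta_t\ell(t,X_t)-\sigma^2(t,X_t))\phi(X_t)]=0$ for $\phi\in C_c(\R)$. Hence $(X,\ell)$ is a solution.

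	\step{Step 2: Uniqueness.} By Proposition~\ref{prp:stability}, the leverage function of any solution is the limit of $\ell^m$. Likewise, the finite-dimensional conditional laws of $X$ given $\F_T$ are the limits of those of $X^m$. These approximations do not depend on the solution. Since $\alpha<2H$ was arbitrary, (i) follows.

	\step{Step 3: The particle table is consistent.} For a deterministic table $m$, let $X^{i,m}$ be its Euler process driven by $(X_0^i,\eta^i,B^i)$. These processes are i.i.d. Fix $k$ and a node $x$. The variables $K_\eps^R(x-X^{i,m}_{t_k})$ lie in $[0,C/\eps]$ and have mean $P_k(x)$, so their variance is at most $CP_k(x)/\eps$. The same bounds hold after multiplication by $\eta_k^i$. Consider the event that the two sample means differ from $P_k(x)$ and $P_k^\eta(x)$ by at most
	\begin{equation}\label{eq:deviation}
		\frac{\delta^{2\alpha}}{2(1+U)}\bigl(P_k(x)+\varpi(x)\bigr).
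	\end{equation}
	By Bernstein's inequality, \eqref{eq:varpi} and \eqref{eq:N}, it fails with probability at most
	\[
		4\exp\bigl(-cN\eps\,\delta^{4\alpha}\varpi(x)\bigr)\le4\exp\bigl(-ch^{-1}\delta^{-1-2\alpha}\bigr).
	\]
	By Hoeffding's inequality, the right-hand side also bounds the probability that the sample mean of $\Psi(X^{i,m},\eta^i)$ differs from its expectation by more than $\delta^\alpha$.

	Up to periodicity there are at most $Ch^{-1}\delta^{-1-\alpha}\log(1/\delta)$ pairs $(k,x)$. So the number of tables is at most $\exp(Ch^{-1}\delta^{-1-\alpha}\log^2(1/\delta))$. For small $\delta$, a union bound shows that with probability at least $1-e^{-1/\delta}$, all the above estimates hold for all tables simultaneously.

	On this event they hold for the realized table $m=m^N$, for which $X^{i,m}=X^i$. By Definition~\ref{def:particle} and \eqref{eq:deviation}, at every node
	\[
		|m_kP_k-P_k^\eta|\le\bigl(C\delta^2+\tfrac12\delta^{2\alpha}\bigr)(P_k+\varpi).
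	\]
	Since $\alpha<1$, the table $m^N$ is consistent for small $\delta$. Theorem~\ref{thm:holder} and Proposition~\ref{prp:stability} now give (ii).
\end{proof}

As a consequence, all bounded continuous path-dependent payoffs are priced correctly in the limit.

\begin{corollary}[Propagation of Chaos]
	Let $(N,h,\eps)$ run through a sequence satisfying \eqref{eq:N} with $\delta\to0$. Then $\frac1N\sum_{i=1}^N\Psi(X^i,\eta^i)\to\E[\Psi(X,\eta)]$ in probability for every bounded continuous $\Psi$ on $C([0,T];\R^2)$. For each fixed $j$, the law of $(X^i,\eta^i)_{i\le j}$ converges weakly to that of $j$ independent copies of $(X,\eta)$.
\end{corollary}

\begin{proof}
	The particles are exchangeable and have bounded coefficients, so the laws of $(X^1,\eta^1)$ are tight. By \cite{Sznitman}, Proposition~2.2, so are the laws of the empirical measures. A countable family of smooth payoffs determines a law on path space. Theorem~\ref{thm:main} therefore identifies every limit with the law of $(X,\eta)$. The second assertion is equivalent to the first, by the same proposition.
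\end{proof}

We close with some comments on what is not covered. A deterministic starting point is excluded by Assumption~\ref{asm}~(iii). Our estimates use that $\E[p_k]$ is comparable to a fixed weight whose logarithm is Lipschitz, and this fails for Gaussian tails near $t=0$. Laplace laws of arbitrarily small width are allowed and the exponents do not depend on the width, but the constants do.

The bounds $L\le\eta\le U$ are used throughout, and unbounded factors would require new arguments. Flat extrapolation, which is common in implementations, would seem to call for a version of Theorem~\ref{thm:liouville} on a half-line. Lastly, condition \eqref{eq:N} comes from a union bound over all tables, and we do not expect the resulting rate in $N$ to be optimal.

\end{document}
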